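\documentclass[a4paper]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\idx}{idx}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\pdeg}{pdeg}
\DeclareMathOperator{\rank}{rank}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\bm{\mathbf m}
\def\bz{\mathbf z}
\def\cM{\mathcal M}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\cO{\mathcal O}
\title{A Torelli theorem for the moduli spaces of Fuchsian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
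\maketitle

\section{Introduction}
The middle convolutions of Katz \cite{Kz} act on the spectral types of Fuchsian
systems on the Riemann sphere as reflections of a Kac-Moody root system
(Crawley-Boevey \cite{CB}). Oshima \cite{Os} proved that they reduce the
indivisible spectral types with a given positive number of accessory parameters
to finitely many \textsl{basic} types. The moduli space attached to a spectral
type is a symplectic variety, the phase space of the isomonodromic deformation,
and it is unchanged by middle convolutions. The list of basic types therefore
serves as a classification of Painlev\'e-type equations (Sakai \cite{Sa}) and
of the moduli spaces themselves (cf.~Boalch \cite{Bo2}). It is a true
classification only if no other canonical transformation identifies the spaces
of two different basic types. A priori such a transformation need not come from
any operation on linear equations.

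In this paper we prove that there is none. In every dimension greater than two,
the moduli space, as an algebraic symplectic variety, determines the basic
spectral type and the position of the singular points (Theorem~\ref{thm:main}).
In \S\ref{sec:val} we show that the degeneration of connections to Higgs
bundles, that is, Simpson's non-abelian Hodge filtration, is determined
birationally by the symplectic variety alone (Theorem~\ref{thm:val}). In
\S\ref{sec:rec} we read off the spectral type from this degeneration.

Torelli theorems for connections \cite{BM} and for parabolic Higgs bundles
\cite{BGL} are known on curves of genus at least two or three. On the sphere the
closest result known to us is due to Nakamura and Rains \cite{NR}, who showed
that the Liouville tori of the autonomous four-dimensional Painlev\'e-type
systems determine the spectral curves.

\section{Spectral types and moduli spaces}
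Let $\bm=(m_{j,\nu})$ be a $(k+1)$-tuple of partitions of $n$ such that
\[
 m_{j,1}\ge\cdots\ge m_{j,n_j}\ge1,\quad
 m_{j,1}+\cdots+m_{j,n_j}=n,\quad n_j\ge2\qquad(j=0,\dots,k).
\]
Put $\idx\bm=\sum_{j,\nu}m_{j,\nu}^2-(k-1)n^2$ and $g=1-\frac12\idx\bm$. Then
\begin{equation}\label{eq:g}
 2g-2=\sum_{j,\nu}(m_{j,1}-m_{j,\nu})m_{j,\nu}
 +\Bigl((k-1)n-\sum_jm_{j,1}\Bigr)n.
\end{equation}
Following \cite{Os}, we call $\bm$ \textsl{basic} if the $m_{j,\nu}$ have no
common divisor greater than $1$ and $\sum_jm_{j,1}\le(k-1)n$. For $g\ge2$ the four
basic tuples
\begin{equation}\label{eq:special}
\begin{aligned}
 &(g,\,g-1,\,1;\ g^2;\ g^2;\ g^2),&&(g^2,\,g-1,\,1;\ g^3;\ g^3),\\
 &(g^3,\,g-1,\,1;\ g^4;\ (2g)^2),&&(g^5,\,g-1,\,1;\ (2g)^3;\ (3g)^2)
\end{aligned}
\end{equation}
are called \textsl{special} (\cite[Example~8.3]{Os}). Here an exponent denotes
repetition of a part. They have $n=dg$ with $d=2$, $3$, $4$ and $6$, respectively.

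\begin{dfn}
Complex numbers $\lambda=(\lambda_{j,\nu})$ with
$\sum m_{j,\nu}\lambda_{j,\nu}=0$ are \textsl{generic} if
$\lambda_{j,\nu}-\lambda_{j,\nu'}\notin\Z$ for $\nu\ne\nu'$ and moreover
$\sum m'_{j,\nu}\lambda_{j,\nu}\notin\Z$ whenever $m'_{j,\nu}$ are integers
with $0\le m'_{j,\nu}\le m_{j,\nu}$ whose sum over $\nu$ is independent of $j$
and different from $0$ and $n$.

Let $\bz=(z_0,\dots,z_k)$ be distinct points of $\PP^1$, and put
$Z=z_0+\dots+z_k$ and $\Omega=\Omega^1_{\PP^1}$. For generic $\lambda$ we denote
by $M(\bm,\bz,\lambda)$ the moduli space of connections
$\nabla:E\to E\otimes\Omega(Z)$ on vector bundles $E$ of rank $n$ whose residue at
$z_j$ is semisimple and has the eigenvalue $\lambda_{j,\nu}$ with multiplicity
$m_{j,\nu}$.
\end{dfn}

These connections are irreducible and $\deg E=0$. Those with trivial $E$ form an
open subset, which is the space of Fuchsian systems
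$\frac{du}{dz}=\sum_j\frac{A_j}{z-z_j}u$ with the prescribed residues. If $\bm$
is basic, $M(\bm,\bz,\lambda)$ is non-empty (\cite{CB}), and it is a smooth
quasi-projective variety of dimension $2g$ with a natural algebraic symplectic
form $\omega$ (\cite{IS}). It is connected by the Riemann-Hilbert correspondence
and \cite[Theorem~5.1.1]{HLR}.

By a \textsl{canonical isomorphism} we mean an isomorphism $f$ of algebraic
symplectic varieties up to scale: $f^*\omega'=c\,\omega$ with a constant $c\ne0$.

\begin{thm}\label{thm:main}
Let $\bm$ and $\bm'$ be basic tuples of negative index and let $\lambda$ and
$\lambda'$ be generic. Suppose that there is a canonical isomorphism
\[
 f:M(\bm,\bz,\lambda)\longrightarrow M(\bm',\bz',\lambda').
\]
Then, after renumbering the singular points and applying a M\"obius
transformation, we have $\bm'=\bm$ and $\bz'=\bz$.
\end{thm}

For very general exponents, additions and middle convolutions give isomorphisms
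of the moduli spaces (\cite{Si2}) which preserve the symplectic forms (\cite{Ya},
\cite{Bo1}). They reduce every indivisible irreducibly realizable tuple of
negative index to a basic one (\cite[Theorem~5.5]{Os}). Hence we have the following.

\begin{crl}
Let $\bm$ and $\bm'$ be indivisible irreducibly realizable tuples of negative
index and let $\lambda$ and $\lambda'$ be very general. If $M(\bm,\bz,\lambda)$ and
$M(\bm',\bz',\lambda')$ are canonically isomorphic, then middle convolutions reduce
$\bm$ and $\bm'$ to the same basic tuple, up to the order of the points.
\end{crl}

Thus the tables of \cite[\S8]{Os} have no redundancy. For example, the moduli
spaces of dimension $4$, $6$ and $8$ fall into exactly $13$, $36$ and $67$
families, and members of different families are never canonically isomorphic.

\begin{rem}
{\rm i)\ } The theorem is algebraic in an essential way. By the Riemann-Hilbert
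correspondence the underlying complex manifold does not depend on $\bz$.

{\rm ii)\ } For index $0$ there are four basic types. Their moduli spaces are
well-known rational surfaces, which are distinguished by the second Betti number.

{\rm iii)\ } We do not determine the relation between $\lambda$ and $\lambda'$ in
Theorem~\ref{thm:main}, and we do not treat isomorphisms which are not canonical.
\end{rem}

In \S\ref{sec:H} and \S\ref{sec:sp} we fix a basic tuple $\bm$ with $g\ge2$,
points $\bz$ and generic $\lambda$.

\section{Degeneration to Higgs bundles}\label{sec:H}
When $\C^\times$ acts on a variety, a function or a form $u$ has \textsl{weight} $i$
if $s^*u=s^iu$ for all $s\in\C^\times$.

\begin{dfn}
A \textsl{Hodge family} is a smooth irreducible quasi-projective variety $\cM$ with
an action of $\C^\times$ and with the following data and properties.
\begin{itemize}
\item[(H1)] There are a smooth morphism $t:\cM\to\C$ of weight $1$ and a relative
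symplectic form $\omega$ of weight $1$. The fibres $M=t^{-1}(1)$ and $H=t^{-1}(0)$
are irreducible of dimension $2g>0$.
\item[(H2)] There is a proper equivariant morphism $\chi:H\to B$, where $B$ is a
vector space whose coordinates have positive weights.
\item[(H3)] The limit $\lim_{s\to0}s\cdot x$ exists for every $x\in\cM$.
\item[(H4)] $\chi$ is surjective and its general fibre is an abelian variety of
dimension $g$.
\end{itemize}
\end{dfn}

Let $\varepsilon$ be the vector field on $H$ generating the action. Then
$\omega|_H=d(\varepsilon\lrcorner\,\omega)$. Holomorphic $1$-forms on an abelian
variety are closed, so the general fibre of $\chi$ is Lagrangian.

We recall the construction of such a family with $M=M(\bm,\bz,\lambda)$. Consider
$t\in\C$, a vector bundle $E$ of rank $n$ and degree $0$, flags
\[
 E|_{z_j}=E_{j,0}\supset E_{j,1}\supset\dots\supset E_{j,n_j}=0,\qquad
 \dim E_{j,\nu-1}/E_{j,\nu}=m_{j,\nu},
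\]
and a $\C$-linear map $\nabla:E\to E\otimes\Omega(Z)$ satisfying
\[
 \nabla(ue)=u\nabla e+t\,e\otimes du,\qquad
 (\Res_{z_j}\nabla-t\lambda_{j,\nu})E_{j,\nu-1}\subset E_{j,\nu}.
\]
Fix rational numbers $0<\alpha_{j,1}<\dots<\alpha_{j,n_j}<1$. If the flags induced on a
subbundle $F$ have graded pieces of dimensions $m'_{j,\nu}$, put
\[
 \pdeg F=\deg F+\sum_{j,\nu}\alpha_{j,\nu}
 \Bigl(m'_{j,\nu}-\frac{\rank F}{n}\,m_{j,\nu}\Bigr).
\]
As $\bm$ is indivisible, we can choose the $\alpha_{j,\nu}$ so that $\pdeg F\ne0$
whenever $0<\rank F<n$. The object is \textsl{stable} if $\pdeg F<0$ for all
$\nabla$-invariant $F$ with $0<\rank F<n$. Stable objects have a quasi-projective moduli
space $\cM$ (\cite{Al}; cf.~\cite[\S5]{IIS}), on which $\C^\times$ acts by
$(\nabla,t)\mapsto(s\nabla,st)$. The fibre over $t=1$ is $M(\bm,\bz,\lambda)$, because its
connections are irreducible and their residues determine the flags. The fibre $H$
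over $t=0$ consists of parabolic Higgs bundles $(E,\varphi)$.

The deformation theory is the standard one (cf.~\cite{IS}). Let $\mathcal E^0$ and
$\mathcal E^1$ be the sheaves of endomorphisms which send each $E_{j,\nu-1}$ into
$E_{j,\nu-1}$ and into $E_{j,\nu}$, respectively. The relative tangent space is the first
hypercohomology of $[\nabla,\cdot\,]:\mathcal E^0\to\mathcal E^1\otimes\Omega(Z)$. The
obstruction to a deformation is detected by its trace, which vanishes since
$\sum m_{j,\nu}\lambda_{j,\nu}=0$. So $t$ is smooth of relative dimension $2g$. The trace
pairing and Serre duality give the relative symplectic form $\omega$, of weight $1$.

Next we define $B$. For a partition $\rho=(\rho_1\ge\rho_2\ge\cdots)$ of $n$, let
$\Gamma_\rho$ be the convex piecewise linear function on $[0,n]$ obtained by joining the
points $(\rho_1+\dots+\rho_l,\,l)$ for $l\ge0$. Put
\begin{equation}\label{eq:gamma}
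 \gamma_\rho(i)=\lceil\Gamma_\rho(i)\rceil=\lfloor\Gamma_\rho(i-1)\rfloor+1
 \qquad(i=1,\dots,n).
\end{equation}
This function takes the value $l$ exactly $\rho_l$ times. Let $\mu_j$ be the partition dual
to $(m_{j,1},\dots,m_{j,n_j})$, write $\gamma_j=\gamma_{\mu_j}$, and put
\begin{gather*}
 \cF_i=\Omega^{\otimes i}\Bigl(\sum_j\bigl(i-\gamma_j(i)\bigr)z_j\Bigr),\qquad
 \delta_i=\deg\cF_i=(k-1)i-\sum_j\gamma_j(i),\\
 \cF=\cF_1\oplus\dots\oplus\cF_n,\qquad B=H^0(\PP^1,\cF).
\end{gather*}
The coordinates on $H^0(\cF_i)$ have weight $i$. We have $\gamma_j(1)=1$,
$\gamma_j(n)=m_{j,1}$ and $\sum_i\gamma_j(i)=\frac12(n+\sum_\nu m_{j,\nu}^2)$. Therefore
\begin{equation}\label{eq:F}
 \cF_1=\Omega,\qquad \delta_n\ge0,\qquad h^0(\cF)-h^1(\cF)=g-1,\qquad\dim B\ge g.
\end{equation}
The inequality $\delta_n\ge0$ is exactly the inequality in the definition of a basic tuple.

\begin{prp}\label{prp:H}
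The characteristic polynomial of $\varphi$ defines a morphism $\chi:H\to B$, and $\cM$
satisfies {\rm(H1), (H2)} and {\rm(H3)}.
\end{prp}
\begin{proof}
Near $z_j$ write $\varphi=A(x)\,dx/x$ in a frame adapted to the flag. Consider a principal
minor of $A$ of size $i$ which has $i_\nu\le m_{j,\nu}$ indices in the $\nu$-th block, and put
$l=\max i_\nu$. At $x=0$ this submatrix is strictly block triangular, so its corank is at
least $l$. Hence the minor is divisible by $x^l$. Since
$i\le\sum_\nu\min\{m_{j,\nu},l\}=\mu_{j,1}+\dots+\mu_{j,l}$, we have $l\ge\gamma_j(i)$. So
$\chi$ takes values in $B$. It is proper by \cite{Yk}, and this also gives (H3) for $x\in H$.

For $x=(E,\nabla)\in M$ we follow Simpson \cite{Si3}. Consider filtrations
$E=F^0\supset F^1\supset\cdots$ by subbundles, ending with $0$, such that
$\nabla F^i\subset F^{i-1}\otimes\Omega(Z)$. By irreducibility the terms other than $0$ and $E$
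are distinct. So $\sum_i\pdeg F^i$ is bounded above, and it takes discrete values. Choose a
filtration for which it is maximal. The associated graded bundle is a parabolic Higgs bundle.
If it were not stable, its maximal destabilizing subbundle $G$ would be graded,
$G=\bigoplus G^i$. The preimages $\widetilde F^{i+1}\subset F^i$ of the $G^i$ would then form a
filtration of the same kind whose sum is larger by $\pdeg G>0$. Hence the graded bundle is stable,
and by the Rees construction it is the limit of $s\cdot x$.

Finally $\cM$ is irreducible because $M$ is and $t$ is smooth. The fixed locus lies in the
complete variety $\chi^{-1}(0)$. Together with (H3) this implies that all fibres of $t$ have the
same cohomology (\cite[Corollary~1.3.3]{HR}). So $H$ is connected.
\end{proof}

\section{Spectral curves}\label{sec:sp}
In this section we prove (H4) and describe the general fibre of $\chi$. Such descriptions
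are known under various hypotheses (cf.~\cite{BK}, \cite{SWW}). We give proofs which cover all
basic tuples.

Let $\theta$ be the tautological $1$-form on the total space of $\Omega(Z)$. In a local
coordinate $x$ we write $\theta=y\,dx$ away from $Z$ and $\theta=y\,dx/x$ near $z_j$. A point
$b=(a_1,\dots,a_n)\in B$ defines the spectral curve
\[
 P_b:=y^n+a_1y^{n-1}+\dots+a_n=0.
\]
Let $U$ be the part of the total space lying over $\PP^1\setminus Z$. It is an open subset of
$\C^2$. Since $\delta_n\ge0$, the $P_b$ have no common zero on $U$. So the general spectral curve
is smooth in $U$ by Bertini's theorem. By varying $a_n$ we also see that it is unramified over any
given point of $\PP^1\setminus Z$.

Over a dense open set $B^\circ\subset B$ the normalizations $C_b$ of the spectral curves form a
smooth projective family $\pi:\cC\to B^\circ$. We shrink $B^\circ$ whenever necessary. Let
$z:\cC\to\PP^1$ be the projection. Near a point over $z_j$ there are analytic coordinates
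$(s,b)$ on $\cC$ with
\begin{equation}\label{eq:loc}
 x=s^e,\qquad y=s^a\cdot(\text{unit}),\qquad a\ge1.
\end{equation}
Hence $\theta$ is a regular $1$-form on the total space $\cC$. Contraction with $d\theta$ gives a
linear map $\kappa_b:B=T_bB\to H^0(C_b,\Omega^1)$. On $U$ it is given by
\begin{equation}\label{eq:kappa}
 \kappa_b(r_1,\dots,r_n)=-\frac{r_1y^{n-1}+\dots+r_n}{\partial_yP_b}\,dx,
\end{equation}
so it is injective. Every meromorphic $1$-form on $C_b$ is uniquely of the form \eqref{eq:kappa}
with meromorphic $i$-differentials $r_i$ on $\PP^1$.

\begin{lmm}\label{lem:incl}
This expression embeds $z_*\Omega^1_{C_b}$ in $\cF$. More precisely, let $\Gamma$ be the
Newton polygon of $P_b$ at $z_j$. If the form is holomorphic over $z_j$, the coefficient of
$(dx/x)^i$ in $r_i$ has order greater than $\Gamma(i-1)$.
\end{lmm}
\begin{proof}
Let $y_1,\dots,y_n$ be the roots of $P_b$ in Puiseux series. Let $w_l\,dx/x$ be the form on the
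$l$-th sheet. By Lagrange interpolation
\[
 \sum_ir_iY^{n-i}=-\sum_lw_l\prod_{l'\ne l}(Y-y_{l'}).
\]
Each $w_l$ has positive order, and a product of $i-1$ of the roots has order at least
$\Gamma(i-1)$. This proves the estimate. Since $\Gamma\ge\Gamma_{\mu_j}$, the order of $r_i$ is
at least $\gamma_j(i)$ by \eqref{eq:gamma}. At a point outside $Z$ we write the form as $w_l\,dx$.
Then $w_l$ has order greater than $-1$, and the same formula shows that $r_i$ is regular.
\end{proof}

\begin{prp}\label{prp:curve}
We have $\dim B=g$, and one of the following holds for general $b$.

{\rm(A)\ } $C_b$ is connected of genus $g$, the map $\kappa_b$ is bijective, and the ramification
indices of $C_b$ over $z_j$ are the parts of $\mu_j$.

{\rm(B)\ } $\bm$ is special with $n=dg$, and $P_b=\prod_{l=1}^g(y^d-c_lq)$. Here $q$ is a fixed
$d$-differential and $\prod_l(Y-c_l)$ is a general monic polynomial of degree $g$. So the weights
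of $B$ are $d,2d,\dots,gd$. Each component of $C_b$ is isomorphic to the curve $T:y^d=q$ of genus one,
whose ramification index over $z_j$ is $n/m_{j,1}$.
\end{prp}
\begin{proof}
Suppose first that $C_b$ is connected. The cokernel of $z_*\Omega^1_{C_b}\subset\cF$ is a torsion
sheaf, so $h^1(\cF)\le h^1(\Omega^1_{C_b})=1$. Then $\dim B=g$ by \eqref{eq:F}. The genus of $C_b$ is
at most $h^0(\cF)=g$, and it is at least $g$ because $\kappa_b$ is injective. Hence $\kappa_b$ is
bijective, and a comparison of Euler characteristics gives $z_*\Omega^1_{C_b}=\cF$.

If $a\ge2$ in \eqref{eq:loc}, then $d\theta$ vanishes at $s=0$, and so does every holomorphic
$1$-form on $C_b$. This is impossible. Thus $a=1$, and the Newton polygon at $z_j$ is $\Gamma_\rho$,
where $\rho$ is the partition formed by the ramification indices. From $\Gamma_\rho\ge\Gamma_{\mu_j}$
we get $\gamma_\rho\ge\gamma_j$. Lemma~\ref{lem:incl} and $z_*\Omega^1_{C_b}=\cF$ give
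$\gamma_\rho\le\gamma_j$. Hence $\rho=\mu_j$ and we have (A).

Suppose that $C_b$ is not connected. By Bertini's theorem the functions $r_i/y^i$ with
$r_i\in H^0(\cF_i)$ generate a field of transcendence degree one. It contains $q_n/y^n$ for a
non-zero section $q_n$ of $\cF_n$, so it contains no non-constant function of $x$. Hence $\delta_i\le0$
for all $i$, and in particular $\delta_n=0$. Moreover, if $\delta_i=0$ and $q_i$ spans $H^0(\cF_i)$, then
$q_i^n/q_n^i$ is constant. Comparing orders at $z_j$ we get $i\,m_{j,1}=n\,\gamma_j(i)$. Put
$r=\gcd(n,m_{0,1},\dots,m_{k,1})$ and $d=n/r$. Then $d$ divides every such $i$, and therefore
\[
 2\le g\le\dim B\le r.
\]
Since $\delta_n=0$, the identity \eqref{eq:g} gives
\[
 0<\sum_{j,\nu}(m_{j,1}-m_{j,\nu})m_{j,\nu}=2g-2\le2r-2.
\]
Call a part $m_{j,\nu}$ small if it is less than $m_{j,1}$. A small part contributes at least
$m_{j,1}-1\ge r-1$ to the sum. For each $j$ the small parts add up to a multiple of $r$. If some
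partition had exactly one small part, this part would contribute at least $r^2>2r-2$. So there are exactly
two small parts, they belong to the same $j$, and all the inequalities are equalities. That is,
$m_{j,1}=r=g=\dim B$ and the small parts are $g-1$ and $1$.

Merging these two parts we get partitions into $d_j=n/m_{j,1}$ equal parts with $\sum_j1/d_j=k-1$.
Then $(d_j)$ is $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$, and $\bm$ is special. The
differential $q=q_d$ has poles of order $d-d/d_j$ and no zeros, and (B) follows.
\end{proof}

Put $K=\C(B)$. Let $C_\eta$ be the generic fibre of $\pi$ and let $J=\Pic^0(C_\eta)$. It is a principally
polarized abelian variety of dimension $g$ over $K$.

\begin{prp}\label{prp:fibre}
$\cM$ is a Hodge family and the generic fibre of $\chi$ is a torsor under $J$. In case {\rm(A)} the
restriction of $\varepsilon\lrcorner\,\omega$ to this fibre corresponds, up to sign, to
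$\theta|_{C_\eta}$ under the identification $H^0(J,\Omega^1)=H^0(C_\eta,\Omega^1)$.
\end{prp}
\begin{proof}
Let $L$ be a line bundle on $C_b$ such that $E=z_*L$ has degree $0$. Multiplication by $\theta$ is a Higgs
field on $E$ with characteristic polynomial $P_b$. Let $E_{j,\nu}$ be the image in $E|_{z_j}$ of
\[
 z_*L\Bigl(-\sum_{z(p)=z_j}\min\{\nu,e_p\}\,p\Bigr),
\]
where $e_p$ is the ramification index. The residue sends $E_{j,\nu-1}$ into $E_{j,\nu}$, and the quotient
of these spaces has dimension $\#\{p\,;\,e_p\ge\nu\}$. In case (A) this number is $m_{j,\nu}$. There is no
proper invariant subbundle, so we obtain a point of $H$.

In case (B) we take $L$ so that $E=E_1\oplus\dots\oplus E_g$ with $\deg E_l=0$, the summands corresponding
to the components of $C_b$. Let $z_0$ be the point carrying the parts $g-1$ and $1$. The last non-zero
step of the above flag at $z_0$ is a sum of $g$ lines, one in each $E_l$. We refine the flag by a line whose
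$g$ components are all non-zero. Up to automorphisms of $(E,\varphi)$ there is only one such line. A proper
invariant subbundle is a sum of $l$ of the summands with $0<l<g$. It does not contain the line, so its
parabolic degree is $\frac lg(\alpha_{0,d}-\alpha_{0,d+1})<0$. Again we obtain a point of $H$.

In both cases the bundles $L$ are parametrized by a torsor $\mathcal A\to B^\circ$ under the relative
Jacobian, and we have an injective morphism $\mathcal A\to\chi^{-1}(B^\circ)$ over $B^\circ$. It is proper,
both varieties are smooth of dimension $2g$, and the target is irreducible. Hence it is an isomorphism.
This proves (H4) and the first assertion.

The form $\varepsilon\lrcorner\,\omega$ pairs $\varphi$, by the trace and Serre duality, with the
deformation class in $H^1(\mathcal E^0)$ of the underlying parabolic bundle. For a deformation
$\xi\in H^1(C_b,\cO)$ of $L$ this pairing is the trace of $\xi\theta$ in $H^1(\PP^1,\Omega)$, which is the
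Serre pairing of $\xi$ and $\theta$ on $C_b$.
\end{proof}

The next lemma is proved by a classical method (cf.~\cite{CG}).

\begin{lmm}\label{lem:end}
In case {\rm(A)} we have $\End_K(J)=\Z$. In particular $J$ has only one principal polarization defined over $K$.
\end{lmm}
\begin{proof}
For $p\in U$ the function $b\mapsto P_b(p)$ on $B$ is affine. Let $U_2\subset U\times U$ be the open set of pairs
for which the linear parts of the two functions are independent. Then
\[
 I=\{(b,p_1,p_2)\in B\times U_2\,;\,P_b(p_1)=P_b(p_2)=0\}
\]
is a bundle of affine spaces over the open set $U_2\subset\C^4$, so $\Pic I=0$. The generic fibre of $I\to B$ is an
open subset of $C_\eta\times C_\eta$, and its Picard group is also trivial.

By \eqref{eq:kappa} and the bijectivity of $\kappa_b$, two points of $C_b\cap U$ have dependent linear parts
if and only if they have the same image under the canonical map of $C_b$. Therefore
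$\Pic(C_\eta\times C_\eta)$ is generated by fibres of the two projections, the diagonal, and the graph of the
hyperelliptic involution if there is one. These divisors act on $J$ as $0$, $1$ and $-1$. A non-zero multiple of any
$K$-endomorphism of $J$ is induced by a divisor defined over $K$, so $\End_K(J)=\Z$. Two principal polarizations
differ by an automorphism, which is $\pm1$, and $-1$ is excluded by positivity.
\end{proof}

\begin{exa}
The weights of $B$ for the $13$ basic tuples with $g=2$ are as follows. A star marks a special tuple.
\begin{center}
\begin{tabular}{|l|c||l|c|}\hline
$11,11,11,11,11$&$2,2$&$222,222,2211\ *$&$3,6$\\
$21,21,111,111$&$2,3$&$33,2211,111111$&$4,6$\\
$31,22,22,1111$&$2,4$&$44,2222,22211\ *$&$4,8$\\
$22,22,22,211\ *$&$2,4$&$44,332,11111111$&$6,8$\\
$211,1111,1111$&$3,4$&$55,3331,22222$&$4,10$\\
$221,221,11111$&$3,5$&$66,444,2222211\ *$&$6,12$\\
$32,11111,11111$&$4,5$&&\\ \hline
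\end{tabular}
\end{center}
Already here the weights do not determine the tuple.
\end{exa}

\section{The valuation at infinity}\label{sec:val}
In this section $\cM$ is an arbitrary Hodge family. We have $\cM\setminus H\simeq M\times\C^\times$, so a
non-zero rational function $r$ on $M$ extends uniquely to an invariant rational function on $\cM$. Let $v(r)$ be its
order along $H$, and call
\[
 \sigma(r):=\bigl(t^{-v(r)}r\bigr)\big|_H
\]
the \textsl{symbol} of $r$. It is a rational function on $H$ of weight $-v(r)$, and every non-zero homogeneous
rational function on $H$ is a symbol. Thus the valuation $v$ of $\C(M)$ determines $H$ birationally, together with the
action of $\C^\times$. The relative Poisson bracket on $\cM$ has weight $-1$. Therefore
\begin{equation}\label{eq:br}
 v(\{r,s\})\ge v(r)+v(s)+1,
\end{equation}
equality holds if and only if $\{\sigma(r),\sigma(s)\}\ne0$, and in that case
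$\sigma(\{r,s\})=\{\sigma(r),\sigma(s)\}$. Valuations with such a property are studied in \cite{HTWZ}.

\begin{thm}\label{thm:val}
Let $\cM$ and $\cM'$ be Hodge families and let $f:M\to M'$ be a canonical isomorphism with
$f^*\omega'=c\,\omega$. Then $f$ transforms $v$ into $v'$. The induced birational map
$H\dashrightarrow H'$ is equivariant, pulls $\omega'$ back to $c\,\omega$, and identifies $\C(B')$ with $\C(B)$.
\end{thm}

We rescale $\omega'$ so that $c=1$ and identify $M'$ with $M$.

Put $N=\chi^{-1}(0)$. It is the set of points of $\cM$ which have a limit as $s\to\infty$, and it contains the fixed
locus. By (H2), (H3) and \cite[Theorem~11.2]{Si1}, the geometric quotient
\[
 X=(\cM\setminus N)/\C^\times
\]
exists and is a complete normal variety. It contains $M$ as an open subset, and $D=X\setminus M$ is irreducible. By
Sumihiro's theorem $\cM\setminus N$ is covered by invariant affine open sets $\Spec R$ with $R=\bigoplus_{i\in\Z}R_i$.
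We call them \textsl{charts}; the sets $\Spec R_0$ cover $X$. For homogeneous $r\in R$ let $[r]\in\C(M)$ denote its
restriction to $t=1$. If $r\in R_i$ is not divisible by $t$, then $v([r])=-i$.

Let $e>0$ be sufficiently divisible. Then every point has a chart containing a unit $u$ of weight $e$, and the functions
$t^e/u$ are local equations of a Cartier divisor $e\Delta$ on $X$. Here $\Delta$ is an effective $\mathbb Q$-divisor
with support $D$. The restriction of $\cO(e\Delta)$ to $D$ is generated by the polynomials of weight $e$ on $B$.
Hence $\Delta$ has non-negative degree on every complete curve in $X$.

The centre of $v'$ on $X'$ is $D'$. So its centre $W$ on $X$ does not meet $M$, that is, $W\subset D$. Put
\[
 \tau:=v'(\Delta)=\tfrac1e\,v'\bigl([t^e/u]\bigr)>0.
\]
If a chart meets $W$, then $v'\ge0$ on $R_0$. Applying this to $r^eu^{-i}$ we get
\begin{equation}\label{eq:est}
 v'([r])\ge-\tau i\qquad(r\in R_i).
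\end{equation}
Equality holds if $r$ does not vanish identically over $W$, since $r$ is then a unit in a smaller chart meeting $W$.

\begin{lmm}\label{lem:symb}
Let $h$ be a polynomial of weight $e>0$ on $B$ such that $\chi^*h$ does not vanish identically over $W$. In a chart
meeting $W$ choose $\tilde h\in R_e$ whose restriction to $H$ is $\chi^*h$. Then $\sigma'([\tilde h])$ is regular on
$H'\setminus N'$. In particular it is constant on the general fibre of $\chi'$.
\end{lmm}
\begin{proof}
Let $Y$ be the normalization of the closure of $M$ in $X\times X'$, with projections $p:Y\to X$ and $q:Y\to X'$. Let
$\widetilde D'\subset Y$ be the strict transform of $D'$. The $\mathbb Q$-Cartier divisor $\tau q^*\Delta'-p^*\Delta$
is supported outside $M$ and has coefficient $0$ along $\widetilde D'$, so its image under $q_*$ is zero. Its negative has
non-negative degree on the curves contracted by $q$. The negativity lemma (\cite[Lemma~3.39]{KM}) gives
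\begin{equation}\label{eq:neg}
 p^*\Delta\le\tau\,q^*\Delta'.
\end{equation}

Replacing $h$ and $\tilde h$ by powers, we may assume that $e$ and $e'=\tau e$ are sufficiently divisible integers.
Let $u'$ be a unit of weight $e'$ in a chart of $\cM'$, and let $y\in\widetilde D'$ be a point lying over this chart.
Choose a chart of $\cM$ around $p(y)$ and in it a lift $h^\flat$ of $\chi^*h$ of weight $e$. Then $[h^\flat]$ is a local
section of $\cO(e\Delta)$. By \eqref{eq:neg} the function $[h^\flat]/[u']$ is regular at $y$.

The chart of $h^\flat$ meets $W=p(\widetilde D')$, and $h^\flat-\tilde h$ is divisible by $t$ where both are defined. So
\eqref{eq:est} gives
\[
 v'\bigl([h^\flat]-[\tilde h]\bigr)\ge-\tau(e-1)>-\tau e=v'([\tilde h]).
\]
Hence the restriction of $[h^\flat]/[u']$ to $\widetilde D'$ is $\sigma'([\tilde h])/\sigma'([u'])$. This rational function is
therefore regular at all points of $\widetilde D'$ over the chart of $u'$. Since $\widetilde D'\to D'$ is proper and $H'$ is normal,
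$\sigma'([\tilde h])$ is regular in that chart. The general fibre of $\chi'$ is complete and connected, which gives the last
assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:val}]
The coordinates of $B$ have no common zero on $H\setminus N$, so there are $h$ and $\tilde h\in R_e$ as in Lemma~\ref{lem:symb}.
By \eqref{eq:est} we can define a ring homomorphism $\varrho:R\to\C(H')$ by
\[
 \varrho(r)=\begin{cases}\sigma'([r])&\text{if }v'([r])=-\tau i,\\ 0&\text{if }v'([r])>-\tau i\end{cases}
 \qquad(r\in R_i).
\]
Note that $\varrho(t)=0$.

\smallskip
Suppose $\tau<1$. For $r\in R_i$ and $s\in R_j$ we have $\{r,s\}\in R_{i+j-1}$, while \eqref{eq:br} and \eqref{eq:est} give
\[
 v'([\{r,s\}])\ge-\tau(i+j)+1>-\tau(i+j-1).
\]
So $\varrho$ kills all brackets. But the brackets generate the unit ideal of $R$, because $\omega$ is non-degenerate.
This is a contradiction.

\smallskip
Suppose $\tau>1$. The function $\bar h=\sigma'([\tilde h])$ has weight $\tau e>0$, so it is not constant. Let
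$\xi=\{\bar h,\cdot\,\}$ be its Hamiltonian vector field on $H'$. Take $r\in R_i\setminus\{0\}$ and suppose that
$\xi^l\sigma'([r])\ne0$. Put $r_l=\{\tilde h,\cdot\,\}^l\,r\in R_{i+l(e-1)}$. The case of equality in \eqref{eq:br}, applied $l$ times,
and \eqref{eq:est} give
\[
 v'([r])+l(1-\tau e)=v'([r_l])\ge-\tau i-\tau l(e-1).
\]
Thus $l(\tau-1)\le v'([r])+\tau i$, and $l$ is bounded. So each $\sigma'([r])$ is killed by a power of $\xi$.

Every element of $\C(M)$ is a quotient of two functions $[r]$, so these symbols generate the field $\C(H')$. As $\xi\ne0$, there
are such a symbol $\bar r$ and $l\ge1$ with $\xi^l\bar r\ne0$ and $\xi^{l+1}\bar r=0$. Then $w=\xi^{l-1}\bar r/\xi^l\bar r$ satisfies
\[
 \xi w=1.
\]
By Lemma~\ref{lem:symb}, $\bar h$ is constant on the general fibre $A'$ of $\chi'$. This fibre is Lagrangian, so $\xi$ is tangent to it
and is a translation invariant vector field on $A'$. Let $A_0$ be the Zariski closure of a general orbit of $\xi$ in $A'$. It is a
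translate of an abelian subvariety, and every orbit of $\xi$ in $A_0$ is Zariski dense. Since $\xi w$ has no poles, the polar divisor
of $w|_{A_0}$ is invariant under $\xi$, hence empty. So $w|_{A_0}$ is constant, which contradicts $\xi w=1$.

\smallskip
Thus $\tau=1$. Now \eqref{eq:br} shows that $\varrho$ preserves Poisson brackets. Its kernel is a proper Poisson ideal containing $t$.
The ring $R/tR$ is the coordinate ring of an irreducible symplectic variety and has no Poisson ideal other than $0$ and itself. So
$\ker\varrho=tR$. This means that $v'([r])=-i=v([r])$ for all $r\in R_i\setminus tR$, and hence $v'=v$.

Taking symbols we obtain an equivariant birational map $H\dashrightarrow H'$, which is symplectic by \eqref{eq:br}. Now $W=D$, so
Lemma~\ref{lem:symb} applies to every non-zero polynomial of positive weight on $B$. It gives $\C(B)\subset\C(B')$, and equality
follows by symmetry.
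\end{proof}

\section{Reconstruction of the spectral type}\label{sec:rec}
We return to a basic tuple with $g\ge2$. In case (A) we show that the form $\theta$ on the total space $\cC$ is determined by its
restrictions to the fibres. The idea of recovering a surface from a $2$-form of rank two on a family of curves is due to Hurtubise
\cite{Hu}.

Since $\theta$ has the form $y\,dx$, it satisfies
\begin{equation}\label{eq:int}
 \theta\wedge d\theta=0,\qquad d\theta\wedge d\theta=0.
\end{equation}
Note also that a regular $1$-form on $\cC$ which vanishes on the fibres of $\pi$ is the pull-back of a $1$-form on $B^\circ$, because
the fibres are complete and connected.

\begin{lmm}\label{lem:theta}
Assume {\rm(A)}.

{\rm i)\ } Suppose $g\ge3$. Then $\theta$ is the only regular $1$-form on $\cC$ which satisfies \eqref{eq:int} and has the given
restrictions to the fibres.

{\rm ii)\ } Suppose $g=2$ and let $\iota$ be the hyperelliptic involution of $\cC$ over $B^\circ$. Then $\iota^*\theta=-\theta$, and $\theta$
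is the only regular $1$-form with this property and the given restrictions to the fibres.
\end{lmm}
\begin{proof}
i) Let $\theta+\pi^*\beta$ be another such form. If $\partial$ is a tangent vector of $C_b$, then $\partial\lrcorner\,d\theta=\pi^*\zeta$
with $\zeta\in T_b^*B$. These covectors $\zeta$ span $T_b^*B$, because $\kappa_b$ is injective. Contracting $(d\theta+\pi^*d\beta)^2=0$
with $\partial$ we get $\zeta\wedge d\beta=0$ for all $\zeta$. Since $g\ge3$, this implies $d\beta=0$. The first equation of \eqref{eq:int}
then gives $\pi^*\beta\wedge d\theta=0$. So $\beta\wedge\zeta=0$ for all $\zeta$, and $\beta=0$.

ii) For $p\in U$ the set $\ell_p=\{b\in B\,;\,P_b(p)=0\}$ is a line in the plane $B$. The points $(b,p)$ with $b\in\ell_p\cap B^\circ$ form a
curve $\Lambda_p\subset\cC$ on which $\theta$ vanishes. By \eqref{eq:kappa}, $\kappa_b$ identifies the direction of $\ell_p$ with the space of
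holomorphic $1$-forms on $C_b$ vanishing at $p$. This has two consequences. First, conjugate points of $C_b\cap U$ define the same line. Second,
all but finitely many lines through a general point $b$ are of the form $\ell_p$.

Hence the map $p\mapsto\ell_p$ from $U$ to the surface of lines in $B$ is dominant, and so it is generically finite. It follows that $\iota$ sends
a general $\Lambda_p$ to one of the finitely many $\Lambda_{p'}$ with $\ell_{p'}=\ell_p$. Now $\iota^*\theta+\theta$ vanishes on the fibres, so it
equals $\pi^*\beta$ for some $\beta$. It also vanishes on $\Lambda_p$. Thus $\beta$ vanishes along a general line, and $\beta=0$. The uniqueness
holds because $\iota^*$ fixes every form pulled back from $B^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The two spaces have the same dimension $2g\ge4$. By Proposition~\ref{prp:fibre} and Theorem~\ref{thm:val} we may identify $\C(B')$ with
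$K=\C(B)$, preserving weights, and the generic fibres of $\chi$ and $\chi'$ are birational over $K$. They are torsors under abelian varieties, so
the birational map is an isomorphism. It induces an isomorphism $J\simeq J'$ over $K$, and it pulls $\varepsilon'\lrcorner\,\omega'$ back to
$c\,\varepsilon\lrcorner\,\omega$.

\smallskip
Case (A, A). \ By Lemma~\ref{lem:end} the isomorphism $J\simeq J'$ preserves the canonical polarizations. By the Torelli theorem over $K$
(\cite{Se}) it is induced, up to sign, by an isomorphism $C_\eta\simeq C'_\eta$. We use this to identify $\cC'$ with $\cC$ over a common open
subset $B^\circ$ of $B$ and $B'$. By Proposition~\ref{prp:fibre} the forms $\theta'$ and $\pm c\,\theta$ have the same restrictions to the fibres,
for a suitable sign. Lemma~\ref{lem:theta} shows that
\[
 \theta'=\pm c\,\theta\quad\text{on }\cC.
\]
As $\theta$ is a multiple of $dz$ and $\theta'$ is a multiple of $dz'$, we get $dz\wedge dz'=0$. So the functions $z$ and $z'$ on $\cC$ are
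algebraically dependent over $\C$.

The variety $\cC$ is birational to a bundle of affine spaces over $U$. Hence $\C(z)$ is algebraically closed in $\C(\cC)$, and so is $\C(z')$.
Therefore $\C(z)=\C(z')$, and after a M\"obius transformation $z'=z$. In particular $n'=n$.

Now fix a point of $\PP^1$ and consider the ramification indices of a general $C_b$ over it. They form the partition $\mu_j\ne(1^n)$ if the point is
$z_j$, and they are all equal to $1$ otherwise. The same holds for $\bz'$ and the partitions $\mu'_j$. Hence, after renumbering, $\bz'=\bz$ and
$\mu'_j=\mu_j$, that is, $\bm'=\bm$.

\smallskip
Case (A, B). \ Here $J'$ has a principal polarization over $K$ for which it is geometrically a product of $g\ge2$ elliptic curves. The only principal
polarization of $J$ over $K$ is that of the Jacobian of a smooth connected curve, which is geometrically indecomposable. So this case does not
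occur, and neither does (B, A).

\smallskip
Case (B, B). \ The weights of the homogeneous elements of $K$ form the group $d\Z$. So $d'=d$, and $\bm'=\bm$ by \eqref{eq:special}. If $d\ne2$, there
are three singular points and nothing remains to be proved.

Suppose $d=2$. Over $K(\sqrt{c_1},\dots,\sqrt{c_g})$ the abelian variety $J$ becomes the constant variety $T^g$, and the Galois group acts on $T^g$ as the
full group of signed permutations. The same holds for $J'$ and $T'$. An isomorphism between constant abelian varieties is constant, so we get a Galois
equivariant isomorphism $T^g\simeq T'^g$. Take a Galois element $s$ which acts on $T^g$ by changing one sign. The image of $1-s$ is then isomorphic to $T$.
On $T'^g$ the element $s$ is a signed permutation such that $1-s$ has rank one. So the image of $1-s$ is a factor, or the diagonal or antidiagonal of two
factors, and it is isomorphic to $T'$. Hence $T\simeq T'$.

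The curves $T$ and $T'$ are the double covers of $\PP^1$ branched at $\bz$ and at $\bz'$. So these two sets of four points are M\"obius equivalent. Finally,
the M\"obius transformations preserving a set of four points permute it transitively, so we can also match the points which carry the partition $(g,g-1,1)$.
\end{proof}

\end{document}
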